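\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Nov}[2]{\widehat{#1}_{#2}}

\title[Counting fibered hyperbolic 5- and 7-manifolds]{Superexponentially many commensurability classes of hyperbolic $5$- and $7$-manifolds that fiber over the circle}
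\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $n=5$ and $n=7$ the hyperbolic $n$-manifolds of volume at most $V$ that fiber smoothly over the circle represent at least $V^{aV}$ commensurability classes, for some $a>0$ and all large $V$. This is optimal up to the value of $a$. In particular there are infinitely many such classes in dimension $5$, which answers a question of Guo. The $5$-manifolds are assembled from right-angled polyhedra attached to the root lattices $D_4$ and $A_4$. We fiber them without a computer, by cutting them into thickened $3$-manifolds and collapsing.
\end{abstract}

\maketitle

\section{Introduction}

All hyperbolic manifolds in this paper are complete and of finite volume. We call such a manifold \emph{fibered} if it admits a smooth locally trivial map onto the circle. The Euler characteristic rules this out in even dimensions. In dimension $3$ every commensurability class contains a fibered manifold, by Agol and Wise \cite{Agol13,Wise21}, and the same is conjectured in all odd dimensions \cite[Conjecture~4.8]{Kielak25}. Italiano, Martelli and Migliorini \cite{IMM23} found the first fibered $5$-manifolds. Their examples lie in a single arithmetic commensurability class. Recently Guo \cite{Guo26} gave a computer-assisted construction of fibered $7$-manifolds in infinitely many classes. The volumes of these manifolds grow linearly, so they account for $O(V)$ classes below volume $V$. Guo's proof ends with Farrell's fibering theorem, which is not available in dimension $5$, and \cite[Question~6.2]{Guo26} asks whether infinitely many classes occur in that dimension.

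We answer this question, and we determine the growth type of the number of classes in both dimensions. Let $F_2$ be the free group on two letters $a,b$.

\begin{maintheorem}\label{thm:main}
Let $n=5$ or $n=7$. There are constants $v_0,v_1,d>0$ and, for every finite-index subgroup $H\le F_2$, an orientable cusped hyperbolic $n$-manifold $M_H$ with the following properties.
\begin{enumerate}
\item $M_H$ is non-arithmetic, and $\vol(M_H)=v_0+[F_2:H]\,v_1$.
\item $M_H$ fibers smoothly over the circle.
\item The fiber is the interior of a compact, connected, orientable, aspherical manifold.
\item No commensurability class contains $M_H$ for more than $d$ subgroups $H$.
\end{enumerate}
\end{maintheorem}

\begin{maincorollary}\label{cor:five}
Hyperbolic $5$-manifolds that fiber over the circle occur in infinitely many commensurability classes.
\end{maincorollary}

\begin{maincorollary}\label{cor:count}
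Let $n=5$ or $n=7$, and let $f_n(V)$ be the number of commensurability classes that contain a fibered hyperbolic $n$-manifold of volume at most $V$. There are constants $c_1,c_2>0$ such that
\[
V^{c_1V}\le f_n(V)\le V^{c_2V}\qquad\text{for all large }V.
\]
\end{maincorollary}

The upper bound holds even for the number of all hyperbolic $n$-manifolds of volume at most $V$ \cite{BGLM02}. Thus requiring a fibration does not change the growth type found by Gelander and Levit \cite{GL14} for all commensurability classes. The case $n=5$ is the main work of the paper and is independent of \cite{Guo26}. The case $n=7$ reassembles two blocks constructed there. We obtain no closed examples and none in dimension at least $9$ (see Section~\ref{sec:questions}).

\subsection*{Outline of the proof}
In Section~\ref{sec:manifold} we place spheres at the points of the lattices $D_4$ and $A_4$ and at the deep holes of $A_4$. This gives two right-angled polyhedra in $\Hy^5$ with infinitely many facets, and two incommensurable arithmetic manifolds. Both lattices are stacks of copies of $D_3\cong A_3$, so the two manifolds can be cut into \emph{blocks} and glued to each other in the manner of Gromov and Piatetski-Shapiro \cite{GPS88}. We glue along a Schreier graph with a single marker, an idea taken from \cite{GL14}.

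Section~\ref{sec:sweep} sets up a substitute for the vanishing of Novikov homology that is strong enough to give a fibration in dimension $5$. A cohomology class \emph{sweeps} a polyhedron if the associated infinite cyclic cover collapses periodically towards one end. This is a variant of the piecewise linear Morse theory of \cite{BB97,JNW21,IMM23}, and it is stable under perturbation of the class (Lemma~\ref{lem:patch}). We then build a block by adding its walls one at a time, in the order given by a linear function on the lattice. The walls are in turn built from thickened $3$-manifolds, and a short calculation with roots shows that each of these has vanishing first $\ell^2$-Betti number (Proposition~\ref{prop:links}). Adding one generator of a right-angled Coxeter group at a time is the method of Davis and Okun \cite{DO01}.

In Section~\ref{sec:blocks} a theorem of Kielak \cite{Kielak20} provides one character that fibers all these $3$-manifolds at once. It follows that each block is swept relative to its incoming boundary. Section~\ref{sec:gluing} glues the blocks, adding a large multiple of the class dual to their boundaries. This scheme of incoming boundaries and large weights is due to Guo \cite{Guo26}.

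\section{Layered right-angled polyhedra and commensurability}\label{sec:manifold}

We use the model $\Hy^5=\R^4\times(0,\infty)$, in which every round sphere in $\R^4$ bounds a hyperplane.

\subsection{Two arrangements of spheres}
Let $\tau$ stand for either letter $D$ or $A$. Put
\[
\Lambda_D=\Bigl\{x\in\Z^4:\sum x_i\text{ is even}\Bigr\},\qquad
\Lambda_A=\Bigl\{x\in\Z^5:\sum x_i=0\Bigr\},
\]
and identify $\Lambda_\tau\otimes\R$ isometrically with $\R^4$. The \emph{roots} are the lattice vectors of squared length $2$. We recall the Delaunay tilings of these lattices \cite{CS99}. For $\Lambda_D$ all cells are cross-polytopes of circumradius $1$. For $\Lambda_A$ the cells are
\[
\Delta_k(x)=\operatorname{conv}\Bigl\{x+\sum_{i\in I}e_i:\ I\subset\{1,\dots,5\},\ |I|=k\Bigr\},
\]
where $1\le k\le4$ and $x\in\Z^5$ has $\sum x_i=-k$. We name the vertices of such a cell by the sets $I$. For $k=1,4$ the cell is a simplex. For $k=2,3$ it has five tetrahedral and five octahedral facets, and its ten vertices lie at distance $\sqrt{6/5}$ from its center $x+\frac k5(1,\dots,1)$. Every octahedral facet separates a cell with $k=2$ from a cell with $k=3$.

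The arrangement $\cS_\tau$ contains a \emph{large} sphere of radius $1$ around each point of $\Lambda_\tau$. For $\tau=A$ it also contains a \emph{small} sphere of radius $1/\sqrt5$ around the center of each cell with $k=2,3$. We identify spheres with their centers, and call two spheres \emph{adjacent} if they are orthogonal. Let $P_\tau\subset\Hy^5$ be the closed region above all the corresponding hemispheres, and let $W_\tau$ be the group generated by the reflections $r_v$, $v\in\cS_\tau$.

Define the \emph{level} by $\ell(x)=x_4$ for $\tau=D$ and by $\ell(x)=-x_5$ for $\tau=A$. For $j\in\Z$, \emph{layer} $j$ is the set of lattice points of level $j$, and $\Pi_j\subset\Hy^5$ is the vertical hyperplane $\{\ell=j\}$. The $j$th \emph{slab} is the set of spheres with $j\le\ell\le j+1$. Layer $0$ is the lattice $D_3$ or $A_3$. We identify both with one lattice $\Lambda_0$ by an isometry that matches the \emph{positive roots} $e_i\pm e_j$ ($i<j\le3$) of $D_3$ with the positive roots $e_i-e_j$ ($i<j\le4$) of $A_3$.

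\begin{lemma}\label{lem:spheres}
\begin{enumerate}
\item Two spheres of $\cS_\tau$ are adjacent or bound balls with disjoint interiors. Two large spheres are adjacent exactly when they differ by a root. A small sphere is adjacent exactly to the ten vertices of its cell.
\item $P_\tau$ is right-angled and $P_\tau/\Lambda_\tau$ has finite volume. Every ideal vertex other than $\infty$ is the point of tangency of two spheres that lie in a common slab.
\item $\Pi_j$ is orthogonal to the hyperplanes of layer $j$ and disjoint from those of all other spheres.
\item The lattices $W_D\rtimes\Lambda_D$ and $W_A\rtimes\Lambda_A$ are arithmetic and incommensurable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The squared distance between two lattice points is $2$ or at least $4$. From the center of a small sphere to a lattice point it is $6/5=1+1/5$ or at least $16/5$. Between the centers of two small spheres it is at least $4/5$.

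(2) By (1), $P_\tau$ is right-angled. For $\tau=A$, cone off each cell with $k=2,3$ from its center, and join the two pyramids over each octahedron. In both cases $\R^4$ is now tiled by simplices, whose five spheres are pairwise adjacent, and by cross-polytopes, whose eight spheres pass through the center of the tile. So the hyperplanes at the vertices $v_i$ of a tile have a common point $(o,h)$, where $h>0$ for a simplex and $h=0$ for a cross-polytope. If $\rho_i$ are the radii and $x=\sum t_iv_i$ is a convex combination, then
\[
\sum t_i\bigl(|x-v_i|^2-\rho_i^2\bigr)=-h^2-|x-o|^2 .
\]
Hence the open balls cover $\R^4$, except for the centers of the cross-polytopes. These points and $\infty$ are the only points of $P_\tau$ at infinity, so $P_\tau/\Lambda_\tau$ has finite volume. Opposite vertices of a cross-polytope are tangent spheres, and in each case some opposite pair lies in one slab.

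(3) Consecutive layers are at distance $1$ for $\tau=D$ and $\sqrt5/2$ for $\tau=A$. The level of a small sphere is $2/5$ or $3/5$ modulo $1$, so its center is at distance at least $1/\sqrt5$ from every layer.

(4) Consider the form $q_\tau(x,y,z)=|x|^2-yz$ on $\Lambda_\tau\oplus\Z^2$. The sphere with center $c$ and radius $\rho$ corresponds to the vector $e=(c,1,|c|^2-\rho^2)$, with $q_\tau(e)=\rho^2$. For our spheres $\rho^{-2}e$ lies in the lattice, and $2\langle e,\cdot\rangle$ is integral on it. So all the reflections preserve the lattice, and so do the translations in $\Lambda_\tau$. By (2), $W_\tau\rtimes\Lambda_\tau$ has finite index in the integral orthogonal group. The forms have six variables and discriminants $-1$ and $-5$ modulo squares. They are therefore not similar over $\Q$, and \cite[2.6]{GPS88} applies.
\end{proof}

A \emph{clique} is a set of pairwise adjacent spheres. As in any right-angled polyhedron, a set of facets meets in a face exactly when the facets are pairwise orthogonal \cite[Theorem~3.1]{Vinberg85}.

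\subsection{The manifolds $M_D$ and $M_A$ and their blocks}\label{sec:arith}
Put $L_0=10\Lambda_0$, choose $t_\tau$ in layer $3$, and let $L_\tau=L_0\oplus\Z t_\tau$. Take the quotients of the adjacency graphs of $\cS_D$ and $\cS_A$ by $L_D$ and $L_A$, and identify them along the image of layer $0$. Call the resulting finite graph $\cG$, and let $W$ be its right-angled Coxeter group. Each slab, taken modulo $L_0$, is a full subgraph of $\cG$. In particular, a subset of a slab of diameter at most $2\sqrt2$ embeds in $\cG$ as a full subgraph. Let
\[
\vartheta\colon W_\tau\rtimes L_\tau\to W
\]
send each reflection to the corresponding generator and $L_\tau$ to $1$.

Let $G$ be a finite-index normal subgroup of $W$ contained in $[W,W]$. It will be chosen in Proposition~\ref{prop:character}. Define
\[
M_\tau=\Hy^5/\vartheta^{-1}(G).
\]
A nontrivial torsion element of $W_\tau\rtimes L_\tau$ is conjugate to the product of the reflections in a nonempty clique, so it survives in $W/[W,W]$. The orientation character also factors through $W/[W,W]$. Thus $M_\tau$ is an orientable arithmetic manifold. It is tiled by copies of $P_\tau/L_\tau$, indexed by the image $\Phi_\tau$ of $W_\tau$ in $W/G$.

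By Lemma~\ref{lem:spheres}(3), the copies of the sets $\Pi_j\cap P_\tau$ form disjoint connected totally geodesic hypersurfaces in $M_\tau$. We call them \emph{floors} and co-orient them by increasing level. They cut $M_\tau$ into \emph{blocks}. The \emph{incoming boundary} $\partial^-B$ of a block $B$ is the part of $\partial B$ on which the co-orientation points inwards.

Let $W_0$ be the group generated by the reflections in layer $0$, and let $\Phi_0$ be its image in $W/G$. The floors of level $0$ modulo $3$ are indexed by $\Phi_\tau/\Phi_0$. There are at least two of them, as one sees in $W/[W,W]$. The complement of their union is connected, since the spheres with $0\le\ell\le3$ generate $\Phi_\tau$. One of these floors is
\[
Z=\Pi_0\big/\bigl(\vartheta^{-1}(G)\cap(W_0\rtimes L_0)\bigr),
\]
and this manifold is the same for $\tau=D$ and $\tau=A$.

\subsection{Hybrids and incommensurability}\label{sec:hybrid}
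The next construction makes sense in any dimension $n\ge4$. Suppose we are given:
\begin{itemize}
\item incommensurable orientable arithmetic hyperbolic $n$-manifolds $M'$ and $M''$;
\item disjoint connected co-oriented totally geodesic hypersurfaces $Z_a,Z_b\subset M'$, properly embedded, whose union has connected complement;
\item a non-separating hypersurface $Z_c\subset M''$ of the same kind, and an isometry $Z_a\cong Z_c$.
\end{itemize}
For $n=5$ we take $M'=M_D$, $M''=M_A$ and $Z_a=Z_c=Z$, and we let $Z_b$ be another floor of level $0$.

Recording the crossings of $Z_a$ and $Z_b$ gives an epimorphism $\pi_1M'\to F_2$. The cover of $M'$ corresponding to a finite-index subgroup $H\le F_2$ consists of copies of $M'\setminus(Z_a\cup Z_b)$ indexed by $H\backslash F_2$. Cut this cover along the lift of $Z_a$ whose co-orientation points into the copy $H$. Insert there the manifold $C$ obtained by cutting $M''$ along $Z_c$, matching the co-orientations. The result is an orientable hyperbolic manifold $M_H$ of volume $\vol(M'')+[F_2:H]\vol(M')$.

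\begin{theorem}\label{thm:commens}
The manifolds $M_H$ are non-arithmetic, and there is a constant $d$ such that each commensurability class contains $M_H$ for at most $d$ subgroups $H$.
\end{theorem}

\begin{proof}
Fix a universal cover $\widetilde C\subset\Hy^n$ of $C$. Develop each $M_H$ so as to extend it, and let $\cC_H\subset\Hy^n$ be the full preimage of $C$. Gluing two copies cyclically shows that $C$ embeds in a finite cover of $M''$, and that the closure of $M_H\setminus C$ embeds in a finite cover of $M'$. By \cite[Lemma~3.5]{GL14}, finite covers of two such pieces cannot overlap in an open set inside a hyperbolic $n$-manifold, $n\ge4$. Hence, if an isometry $g$ conjugates $\pi_1M_{H'}$ to a group commensurable with $\pi_1M_H$, then $g\,\cC_{H'}=\cC_H$. In particular the commensurator of $\pi_1M_H$ preserves $\cC_H$. It is therefore not dense, and $M_H$ is not arithmetic.

Let $\Delta$ be the group of isometries that preserve $\widetilde C$. Together with the reflections in the components of $\partial\widetilde C$, it generates a group that contains a lattice and preserves a locally finite family of hyperplanes. That group is discrete by Borel density, so $d=[\Delta:\pi_1C]$ is finite. Since $\pi_1M_H$ permutes the components of $\cC_H$ transitively, the isometry $g$ above may be taken in $\Delta$. For fixed $H$ there are then at most $d$ possibilities for $\cC_{H'}=g^{-1}\cC_H$. It remains to show that $\cC_H$ determines $H$.

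Pick a point of $\partial\widetilde C$ at which the co-orientation points outwards, and let $z\in Z_a$ be the corresponding point. Let $w$ be a positive word in $a,b$ that ends in $a$. Choose a loop in $M'$ that leaves $z$ on the positive side and then meets $Z_a\cup Z_b$ positively in the sequence $w$, the last meeting being its endpoint. Develop this loop into $\Hy^n$ from the chosen point, using the gluing of $C$. The resulting path $\gamma_w$ does not depend on $H$. In $M_H$ it follows the lifted loop until that lift returns to the cut, where it meets $C$. So $\gamma_w$ meets $\cC_H$ exactly in its two endpoints if and only if $w\in H$ and no shorter initial subword of $w$ ending in $a$ lies in $H$.

These words generate $H$. Indeed, every positive word in $H$ that ends in $a$ is a product of them. Any positive word in $H$ has this form after multiplication by a positive power of $a$ lying in $H$. Finally, $H$ is generated by its positive words, because its Schreier graph is a strongly connected directed graph.
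\end{proof}

\section{Sweeps, walls, and descending links}\label{sec:sweep}

We work with polyhedra and piecewise linear (PL) collapses, written $\searrow$, as in \cite{Hudson69}. Smooth manifolds with corners carry their smooth triangulations. Put $I=[-1,1]$.

\subsection{Sweeping a polyhedron}
Let $X$ be a compact polyhedron and $u\in H^1(X;\Z)$. Represent $u$ by a PL map $X\to\R/\Z$, and let $X_u\to X$ be the pullback of $\R\to\R/\Z$. It has a height function $h\colon X_u\to\R$ and a deck transformation $T$ with $h\circ T=h+1$. For $X'\subset X$, let $X'_u$ be the preimage of $X'$.

\begin{definition}
Let $X'\subset X$ be a compact subpolyhedron. A \emph{front} for $(X,X',u)$ is a closed subpolyhedron $Y\subset X_u$ such that, for some integer $c>0$,
\[
Y\subset TY,\qquad Y\subset\{h\le c\},\qquad\{h\le-c\}\subset Y\cup X'_u,\qquad TY\cup X'_u\searrow Y\cup X'_u,
\]
where the collapse is finite. If a front exists, we say that $u$ \emph{sweeps} $(X,X')$. If $X'=\emptyset$, we say that $u$ sweeps $X$.
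\end{definition}

Classes are restricted and pulled back without change of notation. If $u$ sweeps a pair, it sweeps every union of its components. The next lemma plays the role that homological perturbation plays in \cite{Guo26}.

\begin{lemma}\label{lem:patch}
Let $\varphi,\psi\in H^1(X;\Z)$, and let $S$ be the deck transformation of $X_\psi$ that raises heights by $1$. Suppose that $X_\psi=X'_\psi\cup\bigcup_{j\in\Z}E_j$, where the $E_j$ are compact subpolyhedra with $E_{j+r}=SE_j$ for some $r\ge1$. Put
\[
E'_j=E_j\cap\Bigl(X'_\psi\cup\bigcup_{i<j}E_i\Bigr).
\]
If $\varphi$ sweeps every $(E_j,E'_j)$, then $\varphi+N\psi$ sweeps $(X,X')$ for all large $N$.
\end{lemma}

\begin{proof}
Let $\widehat X$ be the $\Z^2$-cover of $X$ defined by $(\psi,\varphi)$. It has height functions $h_\psi,h_\varphi$ and corresponding deck transformations $S,T$. We write hats for preimages in $\widehat X$. For $u=\varphi+N\psi$, the cover $X_u$ is $\widehat X/\langle ST^{-N}\rangle$, with height $h_\varphi+Nh_\psi$ and deck transformation induced by $T$.

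Choose fronts $Y_j\subset\widehat E_j$ with $Y_{j+r}=SY_j$ and with a common constant $c$. For $N\ge r(2c+2)$ choose integers $s_j$ with
\[
s_{j+r}=s_j-N,\qquad s_j-s_{j+1}\ge2c+2 .
\]
For each $r$-periodic sequence $\epsilon$ of zeros and ones, the set $Y(\epsilon)=\bigcup_jT^{s_j+\epsilon_j}Y_j$ is invariant under $ST^{-N}$. We claim that the image of $Y(0)$ in $X_u$ is a front. The function $s_j+Nh_\psi$ is bounded on $E_j$ independently of $j$, and every point outside $\widehat X'$ lies in some $\widehat E_i\setminus\widehat E'_i$. This gives the three inclusions in the definition.

Since $TY(0)=Y(1)$, it suffices to show that changing $\epsilon$ from $1$ to $0$ on one residue class is a collapse of the image of $Y(\epsilon)\cup\widehat X'$. For $j$ in that class, let $D_j$ be the closure of $T^{s_j+1}Y_j\setminus(T^{s_j}Y_j\cup\widehat E'_j)$. It is compact, it collapses onto its intersection with $T^{s_j}Y_j\cup\widehat E'_j$, and it lies in the range
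\[
s_j-c\le h_\varphi\le s_j+c+1 .
\]
The terms of $Y(\epsilon)$ with index greater than $j$ lie strictly below this range. The terms with index less than $j$, together with $\widehat X'$, are contained in $\widehat X'\cup\bigcup_{i<j}\widehat E_i$. They contain every point of that set with $h_\varphi\le s_j+c+1$, because $s_j+c+1\le s_i-c$ for $i<j$. So within $\widehat E_j\cap\{h_\varphi\le s_j+c+1\}$ they coincide with $\widehat E'_j$. The collapse of $D_j$ is therefore a collapse of $Y(\epsilon)\cup\widehat X'$. The sets $D_j$ for different $j$ lie in disjoint ranges, and those in the given class are permuted by $ST^{-N}$. Hence the collapse descends to $X_u$.
\end{proof}

\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item If $X=X'\cup E_1\cup\dots\cup E_r$ and $u$ sweeps $\bigl(E_j,E_j\cap(X'\cup E_1\cup\dots\cup E_{j-1})\bigr)$ for each $j$, then $u$ sweeps $(X,X')$.
\item If $X\searrow X'$, then every class sweeps $(X,X')$.
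\item If $u$ is represented by a PL fiber bundle $X\to S^1$, then $u$ sweeps $X$.
\item If $u$ sweeps $(X,X')$, then it sweeps $(X\times I,\ X'\times I\cup X\times\partial I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma~\ref{lem:patch} with $\psi=0$. By (1), it is enough to prove (2) for an elementary collapse across a ball. Choose a lift $D$ of the ball and take $Y=\bigcup_{i\le0}T^iD$. For (3) take $Y=\{h\le0\}$. For (4) take $Y\times I$, and use that $K\searrow K'$ implies $K\times I\searrow K'\times I\cup K\times\partial I$.
\end{proof}

\subsection{From sweeps to fibrations}
We write $\Mbar$ for the compact core of a cusped hyperbolic manifold $M$. Its boundary components are closed flat manifolds. A nonzero integral class on a closed flat manifold is represented by a parallel $1$-form, hence by a fiber bundle over $S^1$.

\begin{proposition}\label{prop:fiber}
Let $M$ be a cusped hyperbolic $5$-manifold. If a class $u$ sweeps $\Mbar$ and is nonzero on every component of $\partial\Mbar$, then $\Mbar$ fibers smoothly over the circle.
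\end{proposition}

\begin{proof}
Choose the map representing $u$ to be a PL bundle on $\partial\Mbar$, and let $Y$ be a front with constant $c$. Attach an outer collar to form $M^+=\Mbar\cup(\partial\Mbar\times[0,1])\cong\Mbar$. Put
\[
O=\partial\Mbar_u\cap\{h\le-c-1\},\qquad Y^+=Y\cup(O\times[0,1])\subset M^+_u .
\]
Then $TO\subset Y$, and $TO$ is obtained from $O$ by attaching a product. So $TO\times[0,1]$ collapses onto $O\times[0,1]\cup TO\times\{0\}$. Following this by $TY\searrow Y$ gives
\begin{equation}\label{eq:collapse}
TY^+\searrow Y^+,\qquad TY^+\cap\partial M^+_u\searrow Y^+\cap\partial M^+_u .
\end{equation}

The frontier of $Y^+$ is compact, so $M^+$ has a triangulation whose lift contains $Y^+$ as a full subcomplex. For a vertex $x$ of the lift, let $g(x)$ be the least $j$ with $x\in T^jY^+$. Extend $g$ linearly over simplices. Then $g$ is proper and $g\circ T=g+1$. The set $R=\{g\le1/2\}$ is a derived neighborhood of $Y^+$, and $TR=\{g\le3/2\}$ is a derived neighborhood of $TY^+$. By \eqref{eq:collapse}, $R$ and $TR$ are both regular neighborhoods of $Y^+$ that meet the boundary regularly, and $R$ lies in the interior of $TR$.

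The generalized annulus theorem \cite[Chapter~II]{Hudson69} says that the region between two such neighborhoods of a compact polyhedron is a product cobordism between their frontiers. We apply it inside the compact manifold $g^{-1}[-m-\frac12,\frac52]$, with $m$ a large integer. It shows that $g^{-1}[\frac12,\frac32]$ is a product. Hence $\Mbar$ is the mapping torus of a PL homeomorphism of a compact $4$-manifold.

The last step is the same as in \cite[Section~1]{IMM23}. In dimensions at most $5$, smoothings of PL manifolds exist, extend from the boundary, and are unique up to isotopy \cite{HM74,Munkres60}. Smooth the fiber and extend this smoothing over the product cobordism, which is then a smooth product. The resulting smooth mapping torus is diffeomorphic to $\Mbar$.
\end{proof}

\subsection{Cutting along walls}
Truncate the cusps of $P_\tau$ by small translation-invariant horoballs, of the same size along layer $0$ for both values of $\tau$. From now on blocks are truncated, and hence compact. Fix $\tau$ and one slab. Let $Q$ be the quotient by $L_0$ of the part of the truncated $P_\tau$ that lies over this slab, and let $Q^-$ be its facet in the lower hyperplane $\Pi_j$. Vertical segments identify $(Q,Q^-)$ with $(T^3\times[0,1]^2,\ T^3\times\{0\}\times[0,1])$, so $Q\searrow Q^-$.

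Each sphere $v$ of the slab, taken modulo $L_0$, gives a facet $F_v$ of $Q$. For a nonempty clique $\sigma$ the face $F_\sigma=\bigcap_{v\in\sigma}F_v$ is a truncated convex polytope, hence a ball. We put $F_\emptyset=Q$.

Let $F=F_\sigma$, and let $K$ be a set of spheres adjacent to all members of $\sigma$. Let $F[K]$ be the manifold obtained from $\Phi_\tau\times F$ by gluing the copies $g$ and $gr_v$ along $F\cap F_v$, for all $v\in K$. For $J\subset F$, let $J[K]$ be the image of $\Phi_\tau\times J$. If $K$ contains all spheres of the slab, then $Q[K]$ is the union of the blocks over the slab, and $Q^-[K]$ is its incoming boundary. Every $F[K]$ maps naturally to this union, and we pull classes back along this map.

The copies of $F\cap F_v$ form the \emph{wall} of type $v$. Choose thin collars of the walls that meet each other and the boundary in products. For $K\subset K'$ we identify $F[K]$ with the complement in $F[K']$ of the open collars of the walls of types in $K'\setminus K$. Write $\lk v$ for the set of spheres adjacent to $v$. Then
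\begin{equation}\label{eq:handle}
F[K\cup\{v\}]=F[K]\cup(E\times I),\qquad F[K]\cap(E\times I)=E\times\partial I,
\end{equation}
where $E$ is a union of components of $(F\cap F_v)[K\cap\lk v]$. More precisely, $E$ contains one of each pair of components exchanged by $r_v$. No component is preserved by $r_v$, because $G\subset[W,W]$.

\begin{lemma}\label{lem:faces}
Let $J$ be a union of facets of $F$, none of type in $K$. Suppose that $F\cap F_\sigma\searrow J\cap F_\sigma$ for every clique $\sigma\subset K$, including the empty one. Then every class sweeps $(F[K],J[K])$.
\end{lemma}

\begin{proof}
We use induction on $|K|$. The case $K=\emptyset$ is Lemma~\ref{lem:rules}(2). Otherwise pick $v\in K$ and put $K_1=K\setminus\{v\}$. Starting from $J[K]$, first add $F[K_1]$, which meets $J[K]$ in $J[K_1]$. Then add the collar $E\times I$ of \eqref{eq:handle}. It is attached along $E\times\partial I\cup E'\times I$, where $(E,E')$ is a union of components of
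\[
\bigl((F\cap F_v)[K_1\cap\lk v],\ (J\cap F_v)[K_1\cap\lk v]\bigr).
\]
The induction hypothesis applies to this pair and to $(F[K_1],J[K_1])$. Now use Lemma~\ref{lem:rules}(4) and (1).
\end{proof}

\subsection{Descending links}\label{sec:links}
Choose an epimorphism $\lambda\colon L_0\to\Z$ whose linear extension is positive on the positive roots of $\Lambda_0$. Extend it to $\R^4$ by orthogonal projection onto layer $0$. Reducing modulo $\Z$ gives a map $Q\to\R/\Z$, and hence a class $\lambda$ on every block.

We give a \emph{height} to each sphere of the slab. The spheres in the lower layer have height $-\infty$. A sphere $v$ in the upper layer has height $\lambda(v)$. In a cell $\Delta_2(x)$ of the slab, the upper vertices are the sets that omit $5$. The highest is $\{1,2\}$, and the second highest is $\{1,3\}$. In a cell $\Delta_3(x)$ the highest vertex is $\{1,2,3\}$ and the second highest is $\{1,2,4\}$. We give a small sphere the height of the second highest vertex of its cell, minus a small constant. Thus it lies below two vertices of its cell and above the other eight.

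For $v$ not in the lower layer, the \emph{descending link} $S_v$ is the set of spheres of the slab that are adjacent to $v$ and have smaller height. Five graphs will occur in these sets:
\begin{itemize}
\item the \emph{square}, which is a $4$-cycle;
\item the \emph{diamond}, which is a square with one diagonal;
\item the \emph{prism} and the \emph{cube}, which are the $1$-skeleta of a triangular prism and of a $3$-cube;
\item the \emph{double prism}, which consists of two prisms glued along a square.
\end{itemize}
We call a set of spheres \emph{basic} if its adjacency graph is one of these five.

\begin{proposition}\label{prop:links}
For every $v$ not in the lower layer there are a basic set $R_v\subset S_v$, a union $J_v$ of facets of $F_v$ of types not in $R_v$, and an ordering $u_1,\dots,u_m$ of $S_v\setminus R_v$ such that:
\begin{enumerate}
\item for every clique $\sigma\subset R_v$, including the empty one, $J_v\cap F_\sigma$ is a ball of codimension $0$ in the boundary of the ball $F_v\cap F_\sigma$;
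\item for every $i$, the set $K_i=\lk u_i\cap(R_v\cup\{u_1,\dots,u_{i-1}\})$ is basic.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $R_v$ is the set of all spheres adjacent to both $v$ and $u_1$. Then (1) holds for $J_v=F_v\cap F_{u_1}$, since $J_v\cap F_\sigma$ is a facet of $F_v\cap F_\sigma$. We use this in the first two cases. Note also that, for roots $\alpha$ and $\beta$, the spheres $v-\alpha$ and $v-\beta$ are adjacent exactly when $\alpha\cdot\beta=1$.

\emph{Case 1: $\tau=D$.} We name $v-\alpha$ by $\alpha$. Then $S_v$ consists of the twelve roots $e_4\pm e_i$ $(i\le3)$ and $e_i\pm e_j$ $(i<j\le3)$. Let $u_1=e_4+e_1$. The roots adjacent to it are
\[
R_v=\{e_4\pm e_2,\ e_4\pm e_3,\ e_1\pm e_2,\ e_1\pm e_3\},
\]
and they form a cube. The other three roots in $S_v$ are $e_4-e_1$, $e_2+e_3$ and $e_2-e_3$. They are orthogonal to each other and to $u_1$. Their neighbors in $R_v$ form the squares
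\[
\{e_4\pm e_2,\ e_4\pm e_3\},\quad\{e_4+e_2,\ e_4+e_3,\ e_1+e_2,\ e_1+e_3\},\quad\{e_4+e_2,\ e_4-e_3,\ e_1+e_2,\ e_1-e_3\}.
\]

\emph{Case 2: $v$ is small.} Suppose that the cell of $v$ has $k=2$. Then $S_v$ consists of all pairs except $\{1,2\}$ and $\{1,3\}$, and two pairs are adjacent when they intersect. Let $u_1=\{4,5\}$. Its neighbors form the prism
\[
R_v=\bigl\{\{i,4\},\{i,5\}:i=1,2,3\bigr\}.
\]
The last vertex is $u_2=\{2,3\}$, and $K_2$ is the square $\{2,4\},\{2,5\},\{3,5\},\{3,4\}$. The case $k=3$ reduces to this one by taking complements and replacing each index $i$ by $6-i$.

\emph{Case 3: $\tau=A$ and $v$ is large.} Write $ij$ for $v-(e_i-e_j)$. The large spheres in $S_v$ are the ten spheres $ij$ with $1\le i<j\le5$. Two of them are adjacent when they have the same first index or the same second index. There are also four small spheres in $S_v$, one for each cell in which $v$ is the highest or the second highest vertex. They are not adjacent to each other, and their neighbors in $S_v$ are as follows.
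\begin{center}
\begin{tabular}{lll}
\toprule
sphere&position of $v$ in its cell&neighbors in $S_v$\\\midrule
$p$&$\{1,2\}$&$13,\ 14,\ 15,\ 23,\ 24,\ 25$\\
$p'$&$\{1,2,3\}$&$14,\ 15,\ 24,\ 25,\ 34,\ 35$\\
$q$&$\{1,3\}$&$12,\ 14,\ 15,\ 34,\ 35$\\
$q'$&$\{1,2,4\}$&$13,\ 15,\ 23,\ 25,\ 45$\\\bottomrule
\end{tabular}
\end{center}
The first two rows are prisms. They share the square $\{14,15,24,25\}$, and neither $13$ nor $23$ is adjacent to $34$ or $35$. So their union $R_v$ is a double prism. Add the remaining spheres in the order $p,p',q,q',12,45$. The sets $K_i$ are then the two prisms, the squares $\{14,15,34,35\}$ and $\{13,15,23,25\}$, and the diamonds $\{13,14,15,q\}$ and $\{15,25,35,q'\}$. This proves (2).

The cells of $p$ and $p'$ share an octahedron, and $p$ and $p'$ are tangent at its center. The vertices of this octahedron are $v$, the opposite vertex, and $14,15,24,25$. Let $F^*$ be the horospherical facet of $F_v$ at that ideal vertex. It is a $3$-cube with faces on $p,p',14,15,24,25$. Put
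\[
J_v=(F_v\cap F_p)\cup F^*\cup(F_v\cap F_{p'}).
\]
Let $\sigma\subset R_v$ be a clique. If $\sigma$ lies in the common square, then $J_v\cap F_\sigma$ is a row of three facets of $F_v\cap F_\sigma$, in which consecutive ones share a face and the outer ones are disjoint. Otherwise $\sigma$ lies in just one of the prisms, and $J_v\cap F_\sigma$ is a single facet. This proves (1).
\end{proof}

\section{Sweeping the blocks}\label{sec:blocks}

\subsection{A character that fibers all the pieces}
For a set $K$ of vertices of $\cG$, let $W_K\le W$ be the subgroup it generates. Let $\mathcal K$ be the collection of all such sets that span one of the five basic graphs or consist of two non-adjacent vertices.

For a ring $k$ and a character $\varphi$ of a group $\Gamma$, the \emph{Novikov ring} $\Nov{k\Gamma}{\varphi}$ consists of the formal sums over $\Gamma$ that have only finitely many terms above each value of $\varphi$. We use the following theorem of Kielak \cite[Theorem~5.2]{Kielak20}. It extends Agol's fibering criterion \cite{Agol08} for groups that are residually finite rationally solvable (RFRS).

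\begin{theorem}\label{thm:kielak}
Let $G_0$ be a finitely generated RFRS group. Let $C_*$ be a chain complex of finitely generated free $\Q G_0$-modules whose $\ell^2$-Betti numbers vanish in degrees at most $1$. Then there are a finite-index subgroup $G_1\le G_0$ and a character $\varphi\colon G_1\to\Z$ such that $\Nov{\Q G_1}{\pm\varphi}\otimes_{\Q G_1}C_*$ has no homology in degrees at most $1$, for both signs.
\end{theorem}

(Kielak obtains a nonempty open set of real characters that is invariant under nonzero scalars. Such a set contains an integral character.)

\begin{proposition}\label{prop:character}
There are a finite-index normal subgroup $G$ of $W$, contained in $[W,W]$, and a character $\varphi\colon G\to\Z$ with the following property. For all $K\in\mathcal K$ and $w\in W$, the restriction of $\varphi$ to $G\cap wW_Kw^{-1}$ is nonzero and has finitely generated kernel.
\end{proposition}

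\begin{proof}
Two points, the diamond and the square give infinite virtually abelian groups $W_K$. The prism and the cube give the reflection groups of finite-volume right-angled polyhedra in $\Hy^3$, namely the triangular bipyramid and the ideal octahedron. The double prism gives an amalgam of two prism groups over an infinite subgroup. In all cases the $\ell^2$-Betti numbers of $W_K$ vanish in degrees $0$ and $1$ \cite{Lueck02}; the last case follows from the Mayer--Vietoris sequence.

By \cite[Theorem~2.2]{Agol08}, $W$ has a finite-index RFRS subgroup $G_0$, which we may take inside $[W,W]$. The groups $G_0\cap wW_Kw^{-1}$ fall into finitely many $G_0$-conjugacy classes. Choose a representative $H_i$ of each class and a finite free resolution $C_*(H_i)$ of $\Q$ over $\Q H_i$. Induction preserves $\ell^2$-Betti numbers, so Theorem~\ref{thm:kielak} applies to
\[
C_*=\bigoplus_i\Q G_0\otimes_{\Q H_i}C_*(H_i).
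\]
Let $G_1$ and $\varphi$ be as in that theorem, and let $H=G_1\cap gH_ig^{-1}$ with $g\in G_0$. By the double coset formula, $C_*$ has a $\Q G_1$-summand induced from a free resolution of $\Q$ over $\Q H$. Discarding the terms outside $H$ is a retraction of right $\Q H$-modules from $\Nov{\Q G_1}{\pm\varphi}$ onto $\Nov{\Q H}{\pm\varphi}$. Hence $H_j(H;\Nov{\Q H}{\pm\varphi})=0$ for $j=0,1$.

If $\varphi$ vanished on $H$, the homology in degree $0$ would be $\Q$. So $\varphi|_H\ne0$. The vanishing in degree $1$ for both signs implies that $\ker\varphi|_H$ is finitely generated, by the theorems of Sikorav and Bieri--Neumann--Strebel (see \cite[Section~3]{Kielak20}). Both conclusions pass to finite-index subgroups, so we may take $G$ to be the normal core of $G_1$ in $W$.
\end{proof}

We use this $G$ in Section~\ref{sec:arith}. Composing $\varphi$ with $\vartheta$ gives a class $\varphi$ on $M_D$ and on $M_A$, with the same restriction to $Z$.

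\subsection{Walls and blocks}

\begin{lemma}\label{lem:wall}
For every sphere $v$ not in the lower layer of its slab, $\varphi$ sweeps $F_v[S_v]$.
\end{lemma}

\begin{proof}
We use the notation of Proposition~\ref{prop:links}. Consider the compact orientable $3$-manifolds
\[
J_v[R_v]\qquad\text{and}\qquad(F_v\cap F_{u_i})[K_i]\quad(1\le i\le m).
\]
Their components are irreducible and aspherical. Indeed, the universal cover of each is a convex subset of $\Hy^3$ with horoballs removed, except for $J_v[R_v]$ in Case 3. That manifold consists of such pieces, joined along incompressible boundary tori by copies of $T^2\times I$. The map $\vartheta$ identifies the fundamental group of each component with a group $G\cap wW_Kw^{-1}$, where $K$ is $R_v$ or $K_i$.

Stallings' theorem \cite{Stallings62} says that, on a compact orientable irreducible $3$-manifold with torsion-free fundamental group, a nonzero integral character with finitely generated kernel is represented by a fiber bundle over $S^1$. So Proposition~\ref{prop:character} and Lemma~\ref{lem:rules}(3) show that $\varphi$ sweeps all these $3$-manifolds.

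A ball collapses onto any ball of codimension $0$ in its boundary. By Proposition~\ref{prop:links}(1) and Lemma~\ref{lem:faces}, $\varphi$ therefore sweeps $(F_v[R_v],J_v[R_v])$. By \eqref{eq:handle}, $F_v[S_v]$ is obtained from $F_v[R_v]$ by successively attaching pieces $E\times I$ along $E\times\partial I$, where $E$ is a union of components of $(F_v\cap F_{u_i})[K_i]$. Now apply Lemma~\ref{lem:rules}(4) and (1).
\end{proof}

\begin{theorem}\label{thm:block}
There is an integer $N_1>0$ such that $\varphi+N_1\lambda$ sweeps $(B,\partial^-B)$ for every block $B$ of $M_D$ and of $M_A$.
\end{theorem}

\begin{proof}
Fix a slab. Let $K$ be the set of all its spheres and $K^-$ its lower layer, both modulo $L_0$. We treat the union $X=Q[K]$ of the blocks over this slab, whose incoming boundary is $Q^-[K]=Q^-[K^-]$.

We know that $Q\searrow Q^-$. For a nonempty clique $\sigma\subset K^-$, the ball $F_\sigma$ collapses onto its facet $F_\sigma\cap Q^-$. By Lemma~\ref{lem:faces}, every class sweeps $(Q[K^-],Q^-[K^-])$.

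Now put $X'=Q[K^-]$ and pass to the cover $X_\lambda$. Its walls are indexed by the spheres of the slab modulo $\ker(\lambda|_{L_0})$. List those that are not in the lower layer as $v_j$, $j\in\Z$, in order of height, breaking ties periodically. Adjacent spheres in this list have different heights. Starting from $X'_\lambda$, restore the walls in this order. By \eqref{eq:handle}, the $j$th step attaches $E\times I$ along $E\times\partial I$, where $E$ is a union of components of $F_{v_j}[S_{v_j}]$. The deck transformation shifts the list by a fixed amount. Each attached pair is swept by $\varphi$, by Lemmas~\ref{lem:wall} and~\ref{lem:rules}(4). So Lemma~\ref{lem:patch}, with $\psi=\lambda$, shows that $\varphi+N_1\lambda$ sweeps $(X,X')$ for all large $N_1$.

Lemma~\ref{lem:rules}(1) combines the two steps. Only six slabs occur, so one value of $N_1$ serves for all of them.
\end{proof}

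\section{Gluing the blocks and proof of Theorem~\ref{thm:main}}\label{sec:gluing}

\subsection{Dimension five}

\begin{theorem}\label{thm:five}
For $n=5$, every $\Mbar_H$ fibers smoothly over the circle.
\end{theorem}

\begin{proof}
The manifold $\Mbar_H$ consists of finitely many copies of blocks of $M_D$ and $M_A$. They are glued along co-oriented floors, and each floor is incoming for exactly one of its two sides. The classes $\varphi+N_1\lambda$ on the two sides of a floor have the same restriction to it. By the Mayer--Vietoris sequence, there is a class $\alpha\in H^1(\Mbar_H;\Z)$ that restricts to $\varphi+N_1\lambda$ on every block.

Let $\psi$ be the class dual to the union of all floors. The cover defined by $\psi$ is a union of sets $E_j$, $j\in\Z$, each of which is a disjoint union of copies of the blocks. The set $E_j$ meets $\bigcup_{i<j}E_i$ exactly in its incoming boundary. By Theorem~\ref{thm:block} and Lemma~\ref{lem:patch}, the class $u=\alpha+N\psi$ sweeps $\Mbar_H$ for large $N$.

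It remains to check that $u$ is nonzero on each cusp. Note that $\psi$ vanishes on loops inside a block. A cusp lying over $\infty$ contains such loops representing a conjugate of $L_0$. On this group $\varphi=0$, so $u=N_1\lambda\ne0$. Any other cusp lies over the point of tangency of two spheres in one slab, by Lemma~\ref{lem:spheres}(2). It contains loops inside a block that represent a finite-index subgroup of a conjugate of the infinite dihedral group generated by the two reflections. On this group $\lambda=0$, and $u=\varphi\ne0$ by Proposition~\ref{prop:character}. Proposition~\ref{prop:fiber} now applies.
\end{proof}

The same proof shows that the arithmetic manifolds $M_D$ and $M_A$ are fibered.

\subsection{Dimension seven}
We recall what we need from \cite{Guo26}. That paper considers two right-angled polytopes in $\Hy^7$, whose reflection groups are arithmetic and incommensurable \cite[Lemma~2.5]{Guo26}. One is $P^7$, and we denote the other by $Q^7$. Their facets are colored by vectors of $\mathbb F_2^8=U\oplus\langle\varepsilon_1\rangle$. Each coloring defines an orientable manifold tiled by $256$ copies of the polytope, as in \cite[Proposition~2.4]{Guo26}. Let $M'$ be the manifold for $Q^7$ and $M''$ the one for $P^7$.

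The polytope $Q^7$ has two disjoint distinguished facets $E_0$ and $E_{181}$, and $P^7$ has a distinguished facet $F_8$. All three have color $\varepsilon_1$, and the colors of the facets meeting any one of them span $U$. So their preimages $Z_a,Z_b\subset M'$ and $Z_c\subset M''$ are connected, with tiles labelled by $U$. The facets $E_0$ and $F_8$ coincide as colored polytopes, which gives an isometry $Z_a\cong Z_c$.

Cutting $M'$ along $Z_a\cup Z_b$ gives the connected block $B$ called the \emph{bridge} in \cite{Guo26}. Cutting $M''$ along $Z_c$ gives the \emph{cap} $C$. Each of the three hypersurfaces yields one incoming and one outgoing boundary component. We co-orient it towards the side on which it is incoming. Section~\ref{sec:hybrid} now defines the manifolds $M_H$.

The blocks carry characters $\varphi_B$ and $\varphi_C$. Across a facet of color $c$, their increments depend on the tile label $v$ only through $v\cdot c$. Since $\varepsilon_1\cdot U=0$, the two sides of each hypersurface induce the same class on it. The classes induced on $Z_a$ and $Z_c$ agree by \cite[Lemma~3.4]{Guo26}. The following statement is contained in \cite[Lemmas~3.7 and~5.1]{Guo26}, together with equation (3.1) there.

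\begin{theorem}[Guo]\label{thm:guo}
Let $Y$ be $B$ or $C$.
\begin{enumerate}
\item $H_*(Y,\partial^-Y;\Nov{\Z\pi_1Y}{\varphi_Y})=0$.
\item On $\pi_1Y$, and on the fundamental group of each component of $\partial Y$, the character $\varphi_Y$ is nonzero and has finitely presented kernel. Moreover $\varphi_C$ is onto $\Z$.
\item $\varphi_Y$ is nonzero on the fundamental group of each cusp of $Y$.
\end{enumerate}
\end{theorem}

We also use the fibering criterion employed in \cite[Section~5.3]{Guo26}. It combines Farrell's theorem \cite{Farrell72}, the characterization of finite domination in \cite{Ranicki95,Schuetz06}, and the vanishing of the Whitehead group of a torsion-free $\mathrm{CAT}(0)$ group \cite{BL12}.

\begin{theorem}\label{thm:farrell}
Let $M$ be a cusped hyperbolic manifold of dimension at least $6$, and let $u\colon\Gamma=\pi_1M\to\Z$ be an epimorphism that is nonzero on every cusp. If $\ker u$ is finitely presented and $H_*(\Mbar;\Nov{\Z\Gamma}{\pm u})=0$ for both signs, then $\Mbar$ fibers smoothly over the circle.
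\end{theorem}

The proof of the next theorem follows \cite[Theorem~5.2]{Guo26}. The symmetry used there to pass from $u$ to $-u$ is missing for general $H$, and we use duality in its place.

\begin{theorem}\label{thm:seven}
For $n=7$, every $\Mbar_H$ fibers smoothly over the circle.
\end{theorem}

\begin{proof}
Put $\Gamma=\pi_1M_H$. Choose a class $\alpha$ that restricts to $\varphi_B$ or $\varphi_C$ on each block. Let $\psi$ be dual to the union of the gluing hypersurfaces, and put $u=\alpha+N\psi$. Then $u=\alpha$ on every block. By Theorem~\ref{thm:guo}, $u$ is onto and is nonzero on every cusp. The group $\ker u$ acts on the Bass--Serre tree of the block decomposition. There are finitely many orbits, because $u$ is nonzero on all vertex and edge groups, and the stabilizers are finitely presented. So $\ker u$ is finitely presented.

Let $R=\Nov{\Z\Gamma}{u}$. Triangulate $\Mbar_H$ compatibly with the blocks. In the universal cover, give each lifted block an integer level $\ell$ that increases by $1$ across each positively crossed hypersurface. Every cell lies in $\widetilde Y\setminus\partial^-\widetilde Y$ for exactly one lifted block $\widetilde Y$, and we give it the level of that block. The cellular differential splits as $\partial=\partial_0+\delta$. Here $\partial_0$ is the sum of the differentials of the pairs $(\widetilde Y,\partial^-\widetilde Y)$, and $\delta$ lowers the level by $1$. By Theorem~\ref{thm:guo}(1), $\partial_0$ has a contraction $\Theta$ over $R$. It is induced from contractions over the subrings $\Nov{\Z\pi_1Y}{\alpha}$, which we choose independently of $N$.

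For a basis cell $e$ and $g\in\Gamma$, give $ge$ the height
\[
\alpha(g)+N\ell(ge)=u(g)+N\ell(e).
\]
There is a constant $c$, independent of $N$, such that $\Theta$ raises heights by at most $c$ and $\delta$ lowers them by at least $N-c$. For $N>2c$, the map
\[
\partial\Theta+\Theta\partial=1+\delta\Theta+\Theta\delta
\]
is therefore inverted over $R$ by a geometric series. It is a null-homotopic chain automorphism, so $H_*(\Mbar_H;R)=0$.

Each component of $\partial\Mbar_H$ fibers in the class $u$, so its homology with coefficients in $R$ vanishes. The chain complex of $(\Mbar_H,\partial\Mbar_H)$ over $R$ is thus acyclic, hence contractible, and so is its dual. Inversion in $\Gamma$ gives an anti-isomorphism from $R$ to $\Nov{\Z\Gamma}{-u}$. Poincar\'e--Lefschetz duality now yields $H_*(\Mbar_H;\Nov{\Z\Gamma}{-u})=0$, and Theorem~\ref{thm:farrell} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and its corollaries}

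\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (1) and (4) follow from Section~\ref{sec:hybrid} and Theorem~\ref{thm:commens}, with $v_0=\vol(M'')$ and $v_1=\vol(M')$. Part (2) follows from Theorems~\ref{thm:five} and~\ref{thm:seven} by restricting the fibration to the interior of $\Mbar_H$. Lifting the projection to a finite cover of the circle, we may assume that the fiber is connected. It is two-sided in an orientable manifold, hence orientable. It is homotopy equivalent to an infinite cyclic cover of $M_H$, hence aspherical. This gives (3).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:five} and~\ref{cor:count}]
There are $(m-1)!\,m!$ actions of $F_2$ on $\{1,\dots,m\}$ in which $a$ acts as an $m$-cycle. Each subgroup of index $m$ is the stabilizer of $1$ in exactly $(m-1)!$ transitive actions. So $F_2$ has at least $m!$ subgroups of index $m$, and Theorem~\ref{thm:main} gives
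\[
f_n(v_0+mv_1)\ge m!/d .
\]
This proves Corollary~\ref{cor:five} and, by Stirling's formula, the lower bound in Corollary~\ref{cor:count}. The upper bound is the main theorem of \cite{BGLM02}.
\end{proof}

\section{Further remarks and open questions}\label{sec:questions}

Theorem~\ref{thm:main} falls short of the conjecture that every odd-dimensional hyperbolic manifold is virtually fibered. It does not decide whether the particular polytopes $L_m$ of \cite[Question~6.2]{Guo26} have fibered covers. It also says nothing about closed manifolds, since the class $\lambda$ comes from a cusp.

\begin{question}
Is there a closed hyperbolic $5$-manifold that fibers over the circle?
\end{question}

The construction of Section~\ref{sec:manifold} has an analogue in dimension $9$. The lattice $E_8$ has minimal squared length $2$ and covering radius $1$. So the unit spheres around its points bound a right-angled polyhedron in $\Hy^9$, which has finite volume modulo translations. For a generic linear height function, every descending link is the graph on the $120$ positive roots in which two roots are adjacent when their inner product is $1$. We have not found a decomposition of this graph like those in Proposition~\ref{prop:links}.

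\begin{question}
Does the right-angled Coxeter group of this graph have a finite-index subgroup with a character whose integral Novikov homology vanishes for both signs? Is the corresponding lattice in $\operatorname{Isom}(\Hy^9)$ virtually fibered?
\end{question}

\section*{Use of computers}
The proof for $n=5$ uses no machine computation. The proof for $n=7$ depends on the computations in \cite{Guo26} through the results quoted in Section~\ref{sec:gluing}, and needs no further ones.

\begin{thebibliography}{BGLM02}

\bibitem[Ago08]{Agol08}
I.~Agol, Criteria for virtual fibering, J. Topol. 1 (2008), 269--284.

\bibitem[Ago13]{Agol13}
I.~Agol, The virtual Haken conjecture, Doc. Math. 18 (2013), 1045--1087.

\bibitem[BL12]{BL12}
A.~Bartels and W.~L\"uck, The Borel conjecture for hyperbolic and CAT(0)-groups, Ann. of Math. (2) 175 (2012), 631--689.

\bibitem[BB97]{BB97}
M.~Bestvina and N.~Brady, Morse theory and finiteness properties of groups, Invent. Math. 129 (1997), 445--470.

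\bibitem[BGLM02]{BGLM02}
M.~Burger, T.~Gelander, A.~Lubotzky, and S.~Mozes, Counting hyperbolic manifolds, Geom. Funct. Anal. 12 (2002), 1161--1173.

\bibitem[CS99]{CS99}
J.~H. Conway and N.~J.~A. Sloane, Sphere packings, lattices and groups, 3rd ed., Springer, 1999.

\bibitem[DO01]{DO01}
M.~W. Davis and B.~Okun, Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups, Geom. Topol. 5 (2001), 7--74.

\bibitem[Far72]{Farrell72}
F.~T. Farrell, The obstruction to fibering a manifold over a circle, Indiana Univ. Math. J. 21 (1971/72), 315--346.

\bibitem[GL14]{GL14}
T.~Gelander and A.~Levit, Counting commensurability classes of hyperbolic manifolds, Geom. Funct. Anal. 24 (2014), 1431--1447.

\bibitem[GPS88]{GPS88}
M.~Gromov and I.~Piatetski-Shapiro, Non-arithmetic groups in Lobachevsky spaces, Publ. Math. IH\'ES 66 (1988), 93--103.

\bibitem[Guo26]{Guo26}
L.~Guo, Infinitely many commensurability classes of hyperbolic $7$-manifolds that fiber over the circle, preprint (2026), arXiv:2611.30871.

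\bibitem[HM74]{HM74}
M.~W. Hirsch and B.~Mazur, Smoothings of piecewise linear manifolds, Ann. of Math. Stud. 80, Princeton University Press, 1974.

\bibitem[Hud69]{Hudson69}
J.~F.~P. Hudson, Piecewise linear topology, W.~A. Benjamin, 1969.

\bibitem[IMM23]{IMM23}
G.~Italiano, B.~Martelli, and M.~Migliorini, Hyperbolic $5$-manifolds that fiber over $S^1$, Invent. Math. 231 (2023), 1--38.

\bibitem[JNW21]{JNW21}
K.~Jankiewicz, S.~Norin, and D.~T. Wise, Virtually fibering right-angled Coxeter groups, J. Inst. Math. Jussieu 20 (2021), 957--987.

\bibitem[Kie20]{Kielak20}
D.~Kielak, Residually finite rationally solvable groups and virtual fibring, J. Amer. Math. Soc. 33 (2020), 451--486.

\bibitem[Kie25]{Kielak25}
D.~Kielak, Virtual fibring of manifolds and groups, preprint (2025), arXiv:2510.01805.

\bibitem[L\"uc02]{Lueck02}
W.~L\"uck, $L^2$-invariants: theory and applications to geometry and $K$-theory, Springer, 2002.

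\bibitem[Mun60]{Munkres60}
J.~Munkres, Obstructions to the smoothing of piecewise-differentiable homeomorphisms, Ann. of Math. (2) 72 (1960), 521--554.

\bibitem[Ran95]{Ranicki95}
A.~Ranicki, Finite domination and Novikov rings, Topology 34 (1995), 619--632.

\bibitem[Sch06]{Schuetz06}
D.~Sch\"utz, Finite domination, Novikov homology and nonsingular closed $1$-forms, Math. Z. 252 (2006), 623--654.

\bibitem[Sta62]{Stallings62}
J.~Stallings, On fibering certain $3$-manifolds, in: Topology of $3$-manifolds and related topics, Prentice-Hall, 1962, 95--100.

\bibitem[Vin85]{Vinberg85}
\`E.~B. Vinberg, Hyperbolic reflection groups, Russian Math. Surveys 40 (1985), no.~1, 31--75.

\bibitem[Wis21]{Wise21}
D.~T. Wise, The structure of groups with a quasiconvex hierarchy, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\end{thebibliography}
\end{document}
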